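\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newenvironment{pf}[1][Proof]{\medskip\noindent{\bf #1:} }{\hfill$\square$\medskip}

\begin{document}
\title{\Large Chessboard complexes with spare columns and the optimal\\ balanced Tverberg theorem beyond prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We extend the balanced Tverberg--van Kampen--Flores theorem of Joji\'c, Vre\'cica and \v Zivaljevi\'c to an arbitrary number $r$ of faces, and find the exact size of the simplex that it requires. If $q$ is the least prime power with $q\geq r$, a simplex of dimension $N=(q-1)d+2(r-1)$ suffices (Theorem~\ref{thm:upper}). For large $d$ this value cannot be lowered by one, even if considerably larger faces are allowed (Theorem~\ref{thm:lower}). For infinitely many $r$, the range of face dimensions in which we prove optimality is itself best possible up to an additive constant.
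\end{abstract}

\section{Introduction}

A theorem of van Kampen--Flores type finds $r$ disjoint faces of small dimension in a simplex $\Delta_N$ whose images under a continuous map have a common point. It has one hypothesis on the dimensions of the faces and one on $N$. Our starting point is the following result, which settled Conjecture~6.6 of \cite{bfz}.

\begin{theo}{\em (\cite[Theorem~1.2]{jvz})}\label{thm:jvz}
Suppose that $r$ is a prime power, $d\geq1$, $k\geq 0$, $0\leq s<r$, and
\[ N\geq (r-1)(d+2),\qquad rk+s\geq (r-1)d. \]
Then every continuous $f:\Delta_N\to\R^d$ has $r$ pairwise disjoint faces, $s$ of dimension at most $k+1$ and the others of dimension at most $k$, whose images have a common point.
\end{theo}

The bound on $N$ is tight if $k+1<d$, see \cite{sar,jvz}. If $r$ is not a prime power, the statement fails \cite{mw,aks,bfs}. One can still apply it to the next prime power $q$ and discard the $q-r$ largest faces (compare \cite{frick}), at the price of assuming $N\geq(q-1)(d+2)$. The best lower bounds on $N$ that we know of in this situation are $(r-1)(d+2)$ and the bound of Avvakumov, Karasev and Skopenkov \cite{aks}, which is about $r^2d/(r+1)$. The gap between upper and lower bounds thus grows linearly with $d$.

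Our two main results close this gap. Throughout the paper,
\[
q=\text{least prime power}\geq r,\qquad q'=\text{least prime power}\geq 2r,\qquad t=q-r.
\]

\begin{theo}\label{thm:upper}
Suppose that $r\geq2$ is any integer, $d\geq\max\{1,q-r\}$, $k\geq0$, $0\leq s<r$, and
\begin{equation}\label{eqn:main}
N\geq (q-1)d+2(r-1),\qquad qk+s+(q-r)\geq (q-1)d.
\end{equation}
Then for every continuous $f:\Delta_N\to\R^d$ there are pairwise disjoint faces $\sigma_1,\dots,\sigma_r$ with $f(\sigma_1)\cap\dots\cap f(\sigma_r)\neq\emptyset$, of which $s$ have dimension at most $k+1$ and the others have dimension at most $k$.
\end{theo}

\begin{theo}\label{thm:lower}
For every $r$ that is not a prime power there is a constant $c_r=O(r^4)$ with the following property. If
\begin{equation}\label{eqn:range}
N=(q-1)d+2(r-1)-1,\qquad 0\leq \ell\leq \Big(1-\frac1{q'}\Big)d-c_r,
\end{equation}
then there is a continuous $f:\Delta_N\to\R^d$ such that $f(\sigma_1)\cap\dots\cap f(\sigma_r)=\emptyset$ for all pairwise disjoint faces $\sigma_1,\dots,\sigma_r$ of dimension at most $\ell$.
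\end{theo}

\subsection{Consequences and limits of the two theorems}

\begin{enumerate}
\item[(1)] If $r$ is a prime power, Theorem~\ref{thm:upper} is Theorem~\ref{thm:jvz}.
\item[(2)] The smallest faces allowed by (\ref{eqn:main}) have dimension about $(1-1/q)d$, and $q<q'$. So for every $r$ and all large $d$, the bound on $N$ in Theorem~\ref{thm:upper} is optimal for these faces. The optimal value is $6d+10$ for $r=6$, $15d+26$ for $r=14$, and $22d+38$ for $r=20$.
\item[(3)] More generally, we obtain the exact least $N$ for a whole range of Tverberg prescribable tuples, balanced or not (Theorem~\ref{thm:exact}).
\item[(4)] It is natural to expect that the same $N$ is optimal for all faces of codimension at least two, as it is for prime powers. This is false. For infinitely many $r$, a much smaller $N$ works as soon as $\ell\geq(1-1/q')d$ (Theorem~\ref{thm:jump}).
\end{enumerate}

We do not determine the least $N$ for small $d$ or beyond the range (\ref{eqn:range}). Nor do we study the necessity of the second inequality in (\ref{eqn:main}). We only note that for $q=r+1$ and $s=0$ it reads $rd\leq(r+1)k+1$, while no $N$ works if $rd\geq(r+1)k+3$, by \cite{aks}.

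\subsection{Methods and related work}

The proof of Theorem~\ref{thm:upper} uses a highly acyclic configuration space of $q$ faces, some of which may overlap and are discarded at the end. Dummy vertices and overlapping faces were used for the topological Tverberg problem by Frick and Sober\'on \cite{fs}. (We do not use the main theorem of that paper, whose proof is incomplete.) The new point is that each discarded face saves \emph{two} vertices. The dimensions are controlled by a variant of Frick's proof of Theorem~\ref{thm:jvz} \cite{frick}.

For $r$ not a prime power, the counterexamples in \cite{mw,aks,bfs} come from the $r$-fold Whitney trick. It needs roughly $rd>(r+1)\ell$, so it does not cover the range of Theorem~\ref{thm:lower}. We instead map the skeleton to a space of slightly smaller dimension and separate the multiple points by the remaining coordinates. For double points, such lifting problems are studied in \cite{mel}. The equivariant input is the strengthening in \cite{aks} of \"Ozaydin's theorem \cite{oz}.

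Section~\ref{sec:lift} removes all $r$-fold points away from the points where $q$ disjoint faces meet. The exact number of vertices matters only near those points, which are treated in Section~\ref{sec:local}.

\section{The configuration space}\label{sec:conf}

We write $\Delta(V)$ for the simplex with vertex set $V$. Consider a chessboard with $n$ rows, whose columns are indexed by $V\sqcup V_0$. The columns in $V$ are \emph{ordinary} and those in $V_0$ are \emph{spare}.

A rook placement is a set $\sigma\subset(V\sqcup V_0)\times[n]$. Its rows $\sigma_1,\dots,\sigma_n$ are faces of $\Delta(V\sqcup V_0)$, so a complex of placements is a subcomplex of $\Delta(V\sqcup V_0)^{*n}$. The part of $\sigma$ in the ordinary columns is denoted by $\bar\sigma$. The complex of placements of at most one rook in a single ordinary column is denoted by $[n]$.

\begin{defin}
Take $q$ rows, a spare column $0$ and ordinary columns $1,\dots,q-1$. A facet of the complex $\Theta$ has two rooks in one ordinary column, say in the rows $i\neq j$, and one rook in every other column. The rook in the spare column must be in row $i$ or row $j$. For $m\geq t(q-1)$ let
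\[ \Sigma_m=\Theta^{*t}*[q]^{*(m-t(q-1))}, \]
where different factors use different columns.
\end{defin}

The complex $\Sigma_m$ has $m$ ordinary and $t$ spare columns. It is $S_q$-invariant, of dimension $m+2t-1$.

\begin{prop}\label{prop:rows}
Every face $\sigma$ of $\Sigma_m$ satisfies $|\bar\sigma|\leq m+t$, and has $r$ rows that are pairwise disjoint and contained in $V$.
\end{prop}

\begin{pf}
It suffices to consider facets, for which $|\bar\sigma|=m+t$. Delete the at most $t$ rows that have a rook in a spare column. At least $r$ rows remain, and no column contains two of the remaining rooks.
\end{pf}

\section{The acyclicity of $\Sigma_m$}

\begin{theo}\label{thm:acyclic}
Over any field, $\widetilde H_a(\Sigma_m)=0$ for $a<m+2t-1$.
\end{theo}

\begin{pf}
By the K\"unneth formula for joins, it suffices to show that the $q$-dimensional complex $\Theta$ has $\widetilde H_a(\Theta)=0$ for $a<q$.

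The subcomplex $\Theta_0=[q]^{*q}$ has reduced homology only in degree $q-1$. There it equals $U^{\otimes q}$, where $U=\widetilde H_0([q])$ and the factors are indexed by the columns $0,\dots,q-1$.

Let $\Theta_{v,ij}$ be generated by the facets with two rooks in column $v$, in the rows $i,j$. It is the join of the two points $i,j$ in column $0$, the edge $ij$ in column $v$, and $[q]^{*(q-2)}$. In particular it is contractible. Different complexes $\Theta_{v,ij}$ meet only inside $\Theta_0$, and
\[ \Theta_{v,ij}\cap\Theta_0=\{i,j\}*\{i,j\}*[q]^{*(q-2)} \]
has reduced homology only in degree $q-1$. Hence $\widetilde H_a(\Theta)=0$ for $a<q-1$. Moreover, $\widetilde H_{q-1}(\Theta)$ is the quotient of $U^{\otimes q}$ by all tensors that have the same factor $[i]-[j]$ in position $0$ and in some other position $v$.

Take the basis $u_i=[i]-[q]$, $i<q$, of $U$. A basic tensor with equal factors in the positions $0$ and $v$ vanishes in the quotient. Expanding the relation for $u_i-u_j=[i]-[j]$ shows that exchanging the factors in the positions $0$ and $v$ changes the sign of a basic tensor.

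A basic tensor has $q$ factors chosen from $q-1$ vectors, so two of them are equal. After at most one exchange, one of the two is in position $0$. So the quotient is zero.
\end{pf}

\section{Proof of Theorem~\ref{thm:upper}}

\begin{theo}{\em (Volovikov \cite{vol})}\label{thm:vol}
Let $G=(\Z_p)^\alpha$ act on a finite complex $X$ with $\widetilde H_a(X;\Z_p)=0$ for $a\leq D$, and act without fixed points on the sphere $S^D$. Then there is no $G$-equivariant map $X\to S^D$.
\end{theo}

Call a placement \emph{$(k,s)$-balanced} if each row has at most $k+2$ rooks, and at most $s$ rows have exactly $k+2$. The next proposition adapts the argument of \cite{frick} to overlapping rows.

\begin{prop}\label{prop:balance}
Let $n=p^\alpha$, let $G=(\Z_p)^\alpha$ act on the $n$ rows by translations, and let $k\geq0$ and $0\leq s<n$. Suppose that $\Sigma$ is a $G$-invariant complex of placements such that:
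\begin{enumerate}
\item[(a)] $\widetilde H_a(\Sigma;\Z_p)=0$ for $a<(n-1)(d+2)$;
\item[(b)] $|\bar\sigma|<n(k+2)+s$ for all $\sigma\in\Sigma$;
\item[(c)] $\bar\sigma$ has trivial stabilizer whenever it has no empty row.
\end{enumerate}
Then for every continuous $f:\Delta(V\sqcup V_0)\to\R^d$ there is $\sigma\in\Sigma$ such that $\bar\sigma$ is $(k,s)$-balanced and $f(\sigma_1)\cap\dots\cap f(\sigma_n)\neq\emptyset$.
\end{prop}

\begin{pf}
Call $\sigma$ \emph{bad} if $\bar\sigma$ is not $(k,s)$-balanced. For a bad $\sigma$ we select a nonempty set of rows $\iota(\sigma)$, depending only on $\bar\sigma$. If $\bar\sigma$ has empty rows, we select all of them. Otherwise we select a single row of $\bar\sigma$ of least size. By (c) this can be done equivariantly.

We claim that along a chain of bad faces some row is never selected. Suppose the contrary, and let $\sigma$ be the smallest face of the chain. Sizes are measured in the ordinary columns, and there are two cases.
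\begin{enumerate}
\item[(i)] Some row of $\bar\sigma$ has size at least $k+3$. When this row is selected, all rows have size at least $k+3$. This contradicts (b).
\item[(ii)] At least $s+1$ rows of $\bar\sigma$ have size at least $k+2$. When one of them is selected, it is selected alone, and all rows have size at least $k+2$. This gives $s+1$ distinct nested ordinary parts, each with at least $n(k+2)$ rooks. The largest contradicts (b).
\end{enumerate}

Let $\Psi:\Sigma\to\R^n$ be affine on the barycentric subdivision, equal to the indicator vector of $\iota(\sigma)$ at the barycenter of a bad face $\sigma$, and zero at the other barycenters. If the support of $x$ is bad, then $\Psi(x)$ has a positive coordinate and, by the claim, a zero coordinate.

Consider the equivariant map
\[
\Sigma\to(\R^{d+2})^n,\qquad x=\lambda_1x_1+\dots+\lambda_nx_n\ \mapsto\ \big(\lambda_i,\ \lambda_if(x_i),\ \Psi_i(x)\big)_{i=1}^n .
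\]
The complement of the diagonal maps equivariantly to a sphere of dimension $(n-1)(d+2)-1$ without fixed points. By (a) and Theorem~\ref{thm:vol}, some $x$ is mapped to the diagonal. Then all $\lambda_i=1/n$, all $f(x_i)$ are equal, and the support of $x$ is not bad.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{thm:upper}]
We may assume that $\Delta_N=\Delta(V)$, where $|V|=m=(q-1)d+2r-1$. Since $d\geq t$, the complex $\Sigma_m$ is defined. Extend $f$ to $\Delta(V\sqcup V_0)$, and write
\[ (q-1)d-t=qk_0+s_0,\qquad 0\leq s_0<q. \]
We check the hypotheses of Proposition~\ref{prop:balance} for $n=q=p^\alpha$ and the pair $(k_0,s_0)$.

Condition (a) is Theorem~\ref{thm:acyclic}, since $m+2t-1=(q-1)(d+2)$. Condition (b) follows from Proposition~\ref{prop:rows}, since $m+t=q(k_0+2)+s_0-1$. If a nontrivial element of $G$ fixes $\bar\sigma$, then $\bar\sigma$ has at most $q/p$ different rows, and $q/p<r$ by the choice of $q$. So two of the $r$ pairwise disjoint rows coincide, and are therefore empty. This is (c).

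Take the face $\sigma$ given by Proposition~\ref{prop:balance}, and its $r$ rows from Proposition~\ref{prop:rows}. They are pairwise disjoint faces of $\Delta_N$ whose images have a common point. Their dimensions are at most $k_0+1$, and at most $s_0$ of them are equal to $k_0+1$. By (\ref{eqn:main}), either $k_0<k$, or $k_0=k$ and $s_0\leq s$. In both cases the theorem follows.
\end{pf}

\section{Separating multiple points by extra coordinates}\label{sec:lift}

From now on $r$ is not a prime power. By Bertrand's postulate $q\leq 2r-2$. We put $b=2(q'-r)$.

Points of a simplex are given by their barycentric coordinates, and $x(C)=\sum_{v\in C}x_v$ is the \emph{mass} of $x$ on a set $C$ of vertices. A tuple of points is \emph{disjoint} if their supports are pairwise disjoint. Equivalently, its \emph{overlap} $\sum_{i<j}\langle x_i,x_j\rangle$ is zero. A map \emph{identifies} a tuple if it is constant on it. Two elementary facts will be used several times.

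\begin{enumerate}
\item[(P)] If the points of a disjoint $q$-tuple have equal masses on a set of fewer than $q$ vertices, then these masses are zero.
\item[(D)] Let $\kappa_{ij}\geq0$ be weights on the edges of a complete graph, and let $\deg_i=\sum_j\kappa_{ij}$. If the weights vanish on all edges inside a set $R$, then $\sum_{i\in R}\deg_i\leq\sum_{i\notin R}\deg_i$.
\end{enumerate}

\begin{theo}{\em (Avvakumov, Karasev, Skopenkov \cite{aks})}\label{thm:aks}
If $j$ is not a prime power, then every complex with a free $S_j$-action admits an equivariant map to the complement of the diagonal in $(\R^2)^j$.
\end{theo}

\begin{prop}\label{prop:lift}
Let $K$ be the $\ell$-skeleton of a simplex, let $L\subset K$ be compact, and let $\ell<(1-1/q')n$. Suppose that a continuous map $F:K\to\R^n$ identifies no disjoint $q$-tuple in $L$. Then there are continuous maps $F':K\to\R^n$, arbitrarily close to $F$, and $h:K\to\R^b$ such that $(F',h)$ identifies no disjoint $r$-tuple in $L$.
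\end{prop}

\begin{pf}
By compactness there are $\theta>0$ and an arbitrarily small neighborhood $\mathcal O$ of $F$ such that every $q$-tuple in $L$ identified by a map in $\mathcal O$ has overlap at least $\theta$.

We use the $\ell^1$-metric on $K$. Call a tuple in $L$ \emph{$\varepsilon$-critical} if its points are at mutual distance at least $\varepsilon$ and some $r$ of them form a disjoint tuple. We prove the following statement by descending induction on $j=q',\dots,r$. For $j=r$ and $\varepsilon=2$ it is the proposition.

\begin{quote}
$(*_j)$ For every $\varepsilon>0$ there are $F'\in\mathcal O$ and $h:K\to\R^{2(q'-j)}$ such that $(F',h)$ identifies no $\varepsilon$-critical $j$-tuple.
\end{quote}

For $j=q'$, take a triangulation of $K$ of mesh less than $\varepsilon/2$, and a generic simplexwise affine $F'\in\mathcal O$. Since $q'\ell<(q'-1)n$, the images of $q'$ pairwise disjoint simplices have no common point.

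Now let $r\leq j<q'$, and assume $(*_{j+1})$. Let $Y$ be the compact set of $\varepsilon$-critical $j$-tuples; if $j\geq q$, we keep only those with overlap at least $\theta$. There is an equivariant map $\Phi=(\Phi_1,\dots,\Phi_j):Y\to(\R^2)^j$ that misses the diagonal.

Indeed, if $j$ is not a prime power, apply Theorem~\ref{thm:aks} to the polyhedron of all $j$-tuples in $K$ with mutual distances at least $\varepsilon$. If $j$ is a prime power, then $q\leq j<2r$, and we take $\Phi_i(x)=(\sum_{i'\neq i}\langle x_i,x_{i'}\rangle,0)$. If these $j$ sums had a common value $S$, then $rS\leq(j-r)S$ by (D). This would give $S=0$, although the overlap is positive.

Choose $\eta>0$ such that $\{\Phi_1(x),\dots,\Phi_j(x)\}$ has diameter greater than $2\eta$ for all $x\in Y$. Choose $0<\delta<\varepsilon/2$ such that $|\Phi_i(x)-\Phi_i(x')|<\eta$ for all $i$ whenever corresponding points of $x,x'\in Y$ are at distance less than $\delta$. Let $(F',h)$ be given by $(*_{j+1})$ for $\delta$. The $\varepsilon$-critical $j$-tuples that it identifies form a compact set $Y'\subset Y$.

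Suppose that $x,x'\in Y'$ share a point. Then each point of $x'$ is at distance less than $\delta$ from a point of $x$, since otherwise it would extend $x$ to an identified $\delta$-critical $(j+1)$-tuple. As $2\delta<\varepsilon$, we can reorder $x'$ so that corresponding points are at distance less than $\delta$, and the shared point then has the same index in both tuples. Therefore the fibers over $K$ of the compact set
\[ \Gamma=\{(x_i,\Phi_i(x)) : x\in Y',\ i\in[j]\}\subset K\times\R^2 \]
have diameter less than $\eta$.

It follows that there is a continuous $h':K\to\R^2$ with $|h'(a)-v|<\eta$ for all $(a,v)\in\Gamma$. Near any point of $K$ a constant map has this property, and the property is preserved by partitions of unity. By the choice of $\eta$, the map $h'$ identifies no tuple of $Y'$. So $F'$ and $(h,h')$ satisfy $(*_j)$.
\end{pf}

\section{Configurations of $q$ points with no $r$ equal}\label{sec:local}

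\subsection{Comparison with a product}

Let $\mu\geq3$. We call the first coordinate of $\R^\mu$ the \emph{height}, and the others \emph{horizontal}. For a family $\RR$ of $r$-subsets of $[q]$ let
\[ X(\RR)=\{y\in(\R^\mu)^q : \text{for each $R\in\RR$ the points $y_i$, $i\in R$, are not all equal}\}. \]
For $A\subset[q]$ with $|A|\geq r$, let $F_A\subset(\R^\mu)^A$ be the closed set of configurations in which all points lie on one vertical line and the set of indices of the highest points contains a member of $\RR$. Let $T_A(\RR)$ be the complement of $F_A$. The coordinate projections give a map
\[ \pi:X(\RR)\longrightarrow T(\RR):=\prod_{|A|\geq r}T_A(\RR). \]
If $\RR$ consists of all $r$-subsets, $X(\RR)$ is the space whose homology was computed by Bj\"orner and Welker \cite{bw}. We need the following natural form of that computation.

\begin{lem}\label{lem:product}
The map $\pi$ is $(2(r-1)\mu-3)$-connected.
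\end{lem}

\begin{pf}
The spaces $X(\RR)$ and $T_A(\RR)$ are complements of polyhedra of codimension at least $c=(r-1)\mu$, so they are $(c-2)$-connected. In degrees up to $2c-3$, the reduced homology of $T(\RR)$ is thus the direct sum of that of its factors. By Whitehead's theorem it suffices to prove that
\begin{equation}\label{eqn:split}
\widetilde H_*(X(\RR))\longrightarrow\bigoplus_A\widetilde H_*(T_A(\RR))
\end{equation}
is an isomorphism.

List the sets $A$ as $A_1,A_2,\dots$ in order of non-increasing size. Let $\hat F_A$ be the preimage of $F_A$ in $X_0=(\R^\mu)^q$, and put $X_i=X_{i-1}\setminus\hat F_{A_i}$. The last $X_i$ is $X(\RR)$.

Fix $A=A_i$. For $y\in X_0$, consider the closed ray pointing down from the point whose horizontal part is the mean of those of $y_a$, $a\in A$, and whose height is the maximum of their heights. Let $O$ be the open set of all $y$ such that no $y_j$ with $j\notin A$ lies on this ray. We claim that
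\[ \hat F_A\cap X_{i-1}=\hat F_A\cap O. \]
Let $y\in\hat F_A$. If some $y_j$ with $j\notin A$ is on the ray, then $y\in\hat F_{A\cup\{j\}}$, so $y\notin X_{i-1}$. Conversely, let $y\in\hat F_{A'}$ for an earlier set $A'$, so that $A'\not\subset A$. Since $q<2r$, any two members of $\RR$ meet. Hence the highest points of $A$ and of $A'$ coincide, and the points $y_j$, $j\in A'\setminus A$, lie on the ray. This proves the claim.

The complement of a closed ray is contractible. So the projection of pairs $(O,O\setminus\hat F_A)\to((\R^\mu)^A,T_A(\RR))$ is a homotopy equivalence. By the claim and excision, the projection induces an isomorphism
\[ H_*(X_{i-1},X_i)\cong H_*((\R^\mu)^A,T_A(\RR)). \]
For $j<i$ the space $X_{i-1}$ projects into $T_{A_j}(\RR)$. The five lemma, applied to the triples $(X_0,X_{i-1},X_i)$, now shows by induction that
\[ H_*(X_0,X_i)\to\bigoplus_{j\leq i}H_*((\R^\mu)^{A_j},T_{A_j}(\RR)) \]
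is an isomorphism. For the last $i$ this is (\ref{eqn:split}).
\end{pf}

\subsection{The local model}

Put $\beta=(q-1)\mu+2r-q-1$, and fix $\mu\geq b+3$ so large that
\begin{equation}\label{eqn:mu}
\beta-q+\binom q2\ \leq\ 2(r-1)(\mu-b)-3.
\end{equation}
This is possible, with $\mu=O(r^2)$, because $q-1<2(r-1)$.

Let $B$ be a set of size $\beta$, and let $\Pi$ be the complex of disjoint $q$-tuples in $\Delta(B)$. Let $Q$ be the simplex of all weights $\kappa=(\kappa_{ij})\geq0$ on the edges of the complete graph on $[q]$ whose sum $|\kappa|$ is at most $1$. Let $\RR(\kappa)$ be the family of $r$-sets inside which $\kappa$ vanishes.

\begin{prop}\label{prop:local}
There is an $S_q$-equivariant map $H:\Pi\times Q\to(\R^\mu)^q$ such that $H(z,\kappa)\in X(\RR(\kappa))$ for all $(z,\kappa)$, and the last $b$ coordinates of all $q$ points vanish when $|\kappa|=1$.
\end{prop}

\begin{pf}
We first solve the same problem for $T$ in place of $X$, by defining an equivariant family of maps $\Psi_A$ with $\Psi_A(z,\kappa)\in T_A(\RR(\kappa))$.

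If $r\leq|A|<q$, then $|A|$ is not a prime power. Choose a map from Theorem~\ref{thm:aks} on the complex of disjoint $|A|$-tuples, one for each size $|A|$. Apply it to $(z_i)_{i\in A}$, put the result in the second and third coordinates, and let the other coordinates be zero. These points are not on one vertical line, as required.

For $A=[q]$, split $B=D_0\sqcup D_1\sqcup\dots\sqcup D_\mu$ with $|D_0|=2r-q-1$ and $|D_a|=q-1$ for $a\geq1$. Put $\lambda=1-|\kappa|$, and let the $i$-th point of $\Psi_{[q]}(z,\kappa)$ be
\[ \big(\lambda z_i(D_0)+\deg_i,\ \lambda z_i(D_2),\ \dots,\ \lambda z_i(D_\mu)\big). \]
Suppose that these points lie on one vertical line, and that all $i$ in some $R\in\RR(\kappa)$ have the maximal height $S$. The tuple $z$ is disjoint, so at least $r-|D_0|=t+1$ indices $i\in R$ have $z_i(D_0)=0$, and hence $\deg_i=S$. By (D),
\[ (t+1)S\ \leq\ \sum_{i\in R}\deg_i\ \leq\ \sum_{i\notin R}\deg_i\ \leq\ tS. \]
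So $S=0$. Thus $\kappa=0$, $\lambda=1$, and all $z_i(D_0)=0$. The points $z_i$ have equal masses on each of $D_2,\dots,D_\mu$, hence also on $D_1$. By (P) all these masses vanish, which is absurd.

Note that for $|\kappa|=1$ all the maps $\Psi_A$ use only the first three coordinates.

We now pass from $\Psi$ to $H$. The group $S_q$ permutes the product cells $\tau$ of $\Pi\times Q$ freely. On the relative interior of $\tau$ the family $\RR(\kappa)$ is constant. Let $X_\tau$ and $T_\tau$ be the corresponding spaces, formed in $\R^{\mu-b}\subset\R^\mu$ if $|\kappa|=1$ on $\tau$, and in $\R^\mu$ otherwise. Both spaces grow with $\tau$, and $\Psi(\tau)\subset T_\tau$. The left side of (\ref{eqn:mu}) is $\dim(\Pi\times Q)$, so $\pi:X_\tau\to T_\tau$ is $(\dim\tau)$-connected by Lemma~\ref{lem:product}.

By induction over the orbits of cells, we construct $H$ with $H(\tau)\subset X_\tau$, together with a homotopy from $\pi H$ to $\Psi$ that maps $\tau$ into $T_\tau$. If both are given on $\partial\tau$, the obstruction to extending them over $\tau$ lies in the relative homotopy set of $\pi:X_\tau\to T_\tau$ in degree $\dim\tau$, which is trivial.
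\end{pf}

\section{Proof of Theorem~\ref{thm:lower}}

Keep $b,\mu,\beta$ and $B$ as above, and put
\[ e=d-\mu-\beta,\qquad \nu=(q-1)(\mu+\beta)+2r-2-q,\qquad c_r=\mu+\beta+\nu+1. \]
Then $c_r=O(r^4)$, and (\ref{eqn:range}) implies
\begin{equation}\label{eqn:two}
\ell+\nu<e,\qquad \ell<(1-1/q')(d-b).
\end{equation}
The simplex $\Delta_N$ has $m=(q-1)d+2r-2=(q-1)e+q+\nu$ vertices. Since $m=\beta+(q-1)\beta+(q-1)(e+1)$, we can split them into the set $B$, sets $E_v$ for $v\in B$, and sets $C_0,\dots,C_e$, where all $E_v$ and $C_a$ have size $q-1$.

Let $K$ be the $\ell$-skeleton of $\Delta_N$. By the Tietze theorem it suffices to find a map $K\to\R^d$ that identifies no disjoint $r$-tuple. We construct its coordinates in groups of sizes $e$, $\beta$, $\mu-b$ and $b$.

\subsection{The affine part}

Let $w_0,\dots,w_e$ be the vertices of a simplex in $\R^e$ with barycenter $0$, and let $g_0(x)=\sum_a x(C_a)w_a$. This is a version of the classical example \cite{sar}. A point $x\in K$ has zero mass on some $C_a$, so $g_0(x)$ determines all the masses $x(C_a)$. By (P), a disjoint $q$-tuple in $K$ identified by $g_0$ has zero mass on $C=\bigcup_aC_a$.

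Let $g$ be a generic affine map close to $g_0$, and let $Z$ be the compact polyhedron of disjoint $q$-tuples in $K$ identified by $g$. Then:
\begin{enumerate}
\item[(a)] $g$ is injective on every face with at most $e+1$ vertices;
\item[(b)] the supports of the points of any $z\in Z$ cover all but at most $\nu$ vertices;
\item[(c)] for $z\in Z$, the points $z_1,\dots,z_q$ form a whole fiber of $g|_K$;
\item[(d)] for $z\in Z$, no $z_i$ is supported on $C$.
\end{enumerate}
Property (a) is general position. So is (b), because disjoint faces whose images meet have dimensions adding up to at least $(q-1)e$. Property (d) follows by compactness from the statement about $g_0$.

For (c), suppose that $x$ is another point of the fiber. If $x$ is in the affine hull of the $z_i$, then its support contains the supports of two of them, contrary to (a). Otherwise $g$ identifies $q+1$ affinely independent points, which imposes $qe$ conditions on $g$. The pairs $(z,x)$ depend on at most $m-q+\ell$ parameters, and $m-q+\ell<qe$ by (\ref{eqn:two}). So this does not happen for generic $g$.

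\subsection{The sheets near $Z$}

Let $W\subset\R^e$ be the polyhedron of common values of the tuples in $Z$. By (c), $W$ is homeomorphic to $Z/S_q$.

For $\varepsilon>0$, the \emph{core} of a point $z$ is the set of vertices $v$ with $z_v>\varepsilon$. By (b) and compactness, we can fix $\varepsilon<1/(2m)$ so that the cores of the points of any tuple in $Z$ cover all but at most $\nu$ vertices. All cores are nonempty.

Choose a compact neighborhood $U$ of $W$ with a retraction $\rho:U\to W$. For $y\in U$ let $\mathbf z(y)$ be the unordered disjoint $q$-tuple over $\rho(y)$. By (c), if $U$ is small enough, every $x\in K$ with $g(x)\in U$ is at distance less than $\varepsilon$, in the maximum norm, from a point $\zeta(x)\in\mathbf z(g(x))$. This point is unique and depends continuously on $x$. The support of $x$ contains the core of $\zeta(x)$.

For such $x$ and for $z\in\mathbf z(g(x))$ put
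\[ \xi_z(x)=\sum_v\max\{z_v-\varepsilon,0\}\,x_v . \]
This vanishes exactly when the support of $x$ misses the core of $z$. Writing $z|_B\in\R^B$ for the coordinates of $z$ indexed by $B$, define
\[ g_1(x)=\big(\zeta(x)(E_v)\big)_{v\in B}\ +\sum_{z\in\mathbf z(g(x)),\ z\neq\zeta(x)}\xi_z(x)\,z|_B\ \in\R^B. \]
Extend $g_1$ continuously to $K$, and let $g^+=(g,g_1):K\to\R^{e+\beta}$.

If $z\in Z$, then $g_1(z_i)=(z_i(E_v))_{v\in B}$. So if $g^+$ identifies a disjoint $q$-tuple $z$, then all $z_i(E_v)=0$ by (P), and all $z_i(B)>0$ by (d). Let $W^+$ be the compact set of common values of these tuples. Choose a compact neighborhood $V$ of $W^+$ such that, for every $w=(y,y')\in V$, we have $y\in U$ and all points of $\mathbf z(y)$ have positive mass on $B$. (Some of these sets may be empty, which does no harm.)

The fiber of $g^+$ over $w=(y,y')\in V$ splits into the possibly empty \emph{clusters}
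\[ K_z(w)=\{x\in K: g^+(x)=w,\ \zeta(x)=z\},\qquad z\in\mathbf z(y). \]
Call two points $z\neq z'$ of $\mathbf z(y)$ \emph{compatible at $w$} if there are $x\in K_z(w)$ and $x'\in K_{z'}(w)$ with disjoint supports. This is a closed condition. The coordinates $g_1$ were added in order to make the following lemma true.

\begin{lem}\label{lem:compatible}
All pairs are compatible at $w\in V$ if and only if $w\in W^+$.
\end{lem}

\begin{pf}
The `if' part is clear. Suppose that all pairs are compatible at $w$. The vectors $z|_B$, $z\in\mathbf z(y)$, are nonzero and have disjoint supports, so they are linearly independent. Since $g_1$ is constant on $K_z(w)$, each function $\xi_{z'}$ with $z'\neq z$ is constant there.

By compatibility, some $x\in K_z(w)$ is disjoint from a point of $K_{z'}(w)$, so its support misses the core of $z'$. Hence $\xi_{z'}=0$ on all of $K_z(w)$. Thus $K_z(w)$ lies in the face spanned by the core of $z$ and the vertices that belong to no core. This face has at most $\ell+1+\nu\leq e$ vertices, so $K_z(w)$ is a single point by (a). By compatibility, the resulting $q$ points form a disjoint tuple.
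\end{pf}

\subsection{The remaining coordinates}

On the compact space of all pairs $(w,\{z,z'\})$, choose a continuous function $\kappa^0\geq0$ that vanishes exactly at the compatible pairs. Let $|\kappa^0|(w)$ be its sum over all pairs at $w$. By Lemma~\ref{lem:compatible}, this sum is positive on the boundary of $V$, and after rescaling it exceeds $1$ there. Put
\[ V_0=\{w\in V:|\kappa^0|(w)\leq1\},\qquad \kappa=\kappa^0/\max\{1,|\kappa^0|\}. \]
Then $V_0$ is compact and $W^+\subset V_0\subset\operatorname{int}V$.

Let $x\in K$ with $w=g^+(x)\in V$. Order $\mathbf z(g(x))$ as $z_1,\dots,z_q$, and let $\zeta(x)=z_i$. The points $z_j|_B/z_j(B)$ form a tuple $\bar z\in\Pi$, and $\kappa$ gives a point $\kappa(w)\in Q$. With $H$ from Proposition~\ref{prop:local}, define
\[ (h'(x),h''(x))=H_i(\bar z,\kappa(w))\in\R^{\mu-b}\times\R^b. \]
By equivariance this does not depend on the ordering, and so it is continuous in $x$. Moreover, $h''=0$ over $V\setminus V_0$.

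Consider a disjoint $r$-tuple in the fiber over $w\in V$. Its points lie in different clusters, because the points of one cluster share a nonempty core. These clusters are pairwise compatible, so their indices form a member of $\RR(\kappa(w))$. Therefore $(h',h'')$ does not identify the tuple.

Extend $h'$ continuously to $K$, and let $F=(g^+,h'):K\to\R^{d-b}$. We have shown that every disjoint $r$-tuple identified by $F$ either lies over $V_0$ and is not identified by $h''$, or lies over the complement of $V$.

Take a continuous $\phi:\R^{e+\beta}\to[0,1]$ that is $0$ on $V_0$ and $1$ outside $\operatorname{int}V$. Define the disjoint compact sets
\[ K_{\rm in}=\{x:\phi(g^+(x))\leq1/3\},\qquad K_{\rm out}=\{x:\phi(g^+(x))\geq2/3\}. \]
By compactness, the following holds for all $F'$ close enough to $F$. Every disjoint $r$-tuple identified by $F'$ either lies in $K_{\rm in}$ and is not identified by $h''$, or lies in $K_{\rm out}$.

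Since $W^+\subset V_0$, the map $F$ identifies no disjoint $q$-tuple in $K_{\rm out}$. By (\ref{eqn:two}), Proposition~\ref{prop:lift} applies with $L=K_{\rm out}$. It gives a map $F'$ as close to $F$ as required, and a map $h:K\to\R^b$. Let $\tilde h:K\to\R^b$ be a continuous map equal to $h''$ on $K_{\rm in}$ and to $h$ on $K_{\rm out}$. Then $f=(F',\tilde h):K\to\R^d$ identifies no disjoint $r$-tuple. \hfill$\square$

\section{The size of the simplex in the A-P problem}

The admissible-prescribable problem \cite[Question~6.9]{bfz} asks for which face dimensions some simplex is large enough. Recent results on it are in \cite{bfs}. Our theorems concern its quantitative form.

\begin{defin}
For $\mathbf d=(d_1\leq\dots\leq d_r)$, let $N(d,\mathbf d)$ be the least $N$ such that every continuous $f:\Delta_N\to\R^d$ has pairwise disjoint faces $\sigma_1,\dots,\sigma_r$, with $\dim\sigma_i\leq d_i$, whose images have a common point.
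\end{defin}

\begin{theo}\label{thm:exact}
Suppose that $r$ is not a prime power. Let $k=d_1$, and let $s$ be the number of entries of $\mathbf d$ greater than $k$. If $qk+s+q-r\geq(q-1)d$ and $d_r\leq(1-1/q')d-c_r$, then
\[ N(d,\mathbf d)=(q-1)d+2(r-1). \]
\end{theo}

\begin{pf}
The hypotheses give $d\geq c_r\geq q-r$. Apply Theorem~\ref{thm:upper}, and Theorem~\ref{thm:lower} with $\ell=d_r$.
\end{pf}

The last result shows that the restriction on $d_r$ cannot be removed. Its configuration space goes back to Vu\v ci\'c and \v Zivaljevi\'c \cite{vz}, and its use for $r$ faces is the idea of \cite[Section~3]{fs}.

\begin{theo}\label{thm:jump}
Suppose that $r$ is not a prime power and that $q'$ is a prime less than $2q-1$. If $d_1\geq(1-1/q')d$, then
\[ N(d,\mathbf d)\ \leq\ \tfrac12(q'-1)(d+2)\ \leq\ (q-2)(d+2). \]
For $d\geq2(q-r)$ this is less than $(q-1)d+2(r-1)$. There are infinitely many such $r$, and the first is $r=14$.
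\end{theo}

\begin{pf}
Put $p=q'\geq2r+1$. Take $\frac12(p-1)(d+2)+1$ ordinary columns and rows indexed by $\Z_p$. In each column allow the subsets of the sets $\{i,i+1\}$. The resulting complex is a join of circles, that is, a sphere of dimension $(p-1)(d+2)+1$. Let $\Sigma$ be its skeleton of dimension $(p-1)(d+2)$.

Write $(p-1)d=pk+s$ with $0\leq s<p$. Then $\Sigma$ satisfies the hypotheses of Proposition~\ref{prop:balance} with $n=p$. We obtain $p$ faces of dimension at most $\lceil(1-1/p)d\rceil$ whose images have a common point. The rows $0,2,\dots,2r-2$ are pairwise disjoint, which proves the bound.

By Dirichlet's theorem there are infinitely many primes $2r+1$ with $6\mid r$ and $35\mid r+1$. For these, neither $r$ nor $r+1$ is a prime power, so $q'=2r+1<2q-1$. For $r=14$ we have $q=16$ and $q'=29$.
\end{pf}

\begin{thebibliography}{BFZ}{\small

\bibitem[AKS]{aks} S.~Avvakumov, R.~Karasev, A.~Skopenkov. Stronger counterexamples to the topological Tverberg conjecture. {\em Combinatorica} 43 (2023); arXiv:1908.08731.

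\bibitem[BW]{bw} A.~Bj\"orner, V.~Welker. The homology of ``$k$-equal'' manifolds and related partition lattices. {\em Adv. Math.} 110 (1995), 277--313.

\bibitem[BFS]{bfs} P.V.M.~Blagojevi\'c, F.~Frick, N.~Sadovek. The Admissible-Prescribable conjecture. arXiv:2612.02152.

\bibitem[BFZ]{bfz} P.V.M.~Blagojevi\'c, F.~Frick, G.M.~Ziegler. Tverberg plus constraints. {\em Bull. London Math. Soc.} 46 (2014), 953--967.

\bibitem[F]{frick} F.~Frick. On affine Tverberg-type results without continuous generalization. arXiv:1702.05466 (subsumed in \cite{bfs}).

\bibitem[FS]{fs} F.~Frick, P.~Sober\'on. The topological Tverberg problem beyond prime powers. arXiv:2005.05251 (with an erratum).

\bibitem[JV\v Z]{jvz} D.~Joji\'c, S.T.~Vre\'cica, R.T.~\v Zivaljevi\'c. Symmetric multiple chessboard complexes and a new theorem of Tverberg type. {\em J. Algebraic Combin.} 46 (2017), 15--31; arXiv:1502.05290.

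\bibitem[MW]{mw} I.~Mabillard, U.~Wagner. Eliminating higher-multiplicity intersections, I and II. arXiv:1508.02349 and arXiv:1601.00876.

\bibitem[Me]{mel} S.A.~Melikhov. Lifting generic maps to embeddings. The double point obstruction. arXiv:1711.03518.

\bibitem[\"Oz]{oz} M.~\"Ozaydin. Equivariant maps for the symmetric group. Unpublished manuscript, 1987.

\bibitem[Sar]{sar} K.S.~Sarkaria. A generalized van Kampen--Flores theorem. {\em Proc. Amer. Math. Soc.} 111 (1991), 559--565.

\bibitem[Vol]{vol} A.Yu.~Volovikov. On a topological generalization of the Tverberg theorem. {\em Math. Notes} 59 (1996), 324--326.

\bibitem[V\v Z]{vz} A.~Vu\v ci\'c, R.T.~\v Zivaljevi\'c. Note on a conjecture of Sierksma. {\em Discrete Comput. Geom.} 9 (1993), 339--349.

}\end{thebibliography}
\end{document}
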